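\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumitem}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\bF}{\mathbf{F}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\acts}{\curvearrowright}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dom}{dom}
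\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cor}{cor}

\title{Orbit equivalence and mixing of surface group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37A20, 37A25, 20F65}

\begin{document}

\begin{abstract}
Let $\Gamma$ be the fundamental group of a closed surface of Euler characteristic $\chi<0$. We prove that every ergodic treeable probability-measure-preserving (pmp) equivalence relation of cost $1-\chi$ is generated by a free mixing action of $\Gamma$. Thus $\Gamma$ and the free group $\bF_{1-\chi}$ have exactly the same orbit equivalence classes of free ergodic actions. Each class is moreover weakly dense in the space of actions of $\Gamma$. With total weak mixing in place of mixing, the same holds for all groups built from free groups by repeatedly attaching surfaces.

The proof slides the edges of a treeing until its contours look like those of the wired uniform spanning forest. The missing edges can then be filled in so that the surface relator holds exactly.
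\end{abstract}

\maketitle

\section{Introduction}

A pmp action $\beta:\Gamma\acts(X,\mu)$ of a countable group is \textbf{mixing} if $\mu(\beta(\gamma)A\cap B)\to\mu(A)\mu(B)$ as $\gamma\to\infty$, for all measurable $A$ and $B$. For torsion-free $\Gamma$ it is \textbf{totally weak mixing} if each nontrivial element acts as a weakly mixing transformation, which is a weaker property. We write $\cR_\beta$ for the orbit equivalence relation of $\beta$.

Let $2\le n<\infty$. By theorems of Gaboriau \cite{Gab00} and Hjorth \cite{Hjo06}, the relations generated by free ergodic actions of $\bF_n$ are precisely the ergodic treeable relations of cost $n$. There is much freedom in the choice of the generating action. Miller and Tserunyan \cite[Theorem~1.3]{MT} made each free generator ergodic, and Dai \cite{Dai} dealt with some longer words. Wr\'obel \cite{Wro26} made the action totally weak mixing, and recorded Tucker-Drob's question of whether it can be made mixing. Bowen \cite{Bow15} showed that every orbit equivalence class of free actions is weakly dense in the space $A(\bF_n,X,\mu)$ of all actions. These arguments alter the generators at will, which is possible because there is no relator to respect.

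Surface groups are the natural test of whether this freedom comes from freeness of the group or from treeability of the relation. Let $\Gamma$ be the fundamental group of a closed surface of Euler characteristic $1-n$. Conley, Gaboriau, Marks and Tucker-Drob \cite{CGMT} proved that every free pmp action of $\Gamma$ is treeable, of cost $n$. In the opposite direction, the measure equivalence between $\Gamma$ and $\bF_n$ shows only that a treeable relation of cost $n$ has some \emph{extension} which is generated by $\Gamma$. We show that no extension is needed, and that the action can be chosen mixing.

\begin{thm}\label{thm:main}
Let $\Gamma$ be the fundamental group of a closed connected surface, orientable or not, of Euler characteristic $1-n<0$. For every free ergodic pmp action $\alpha:\bF_n\acts(X,\mu)$ there is a free mixing pmp action $\beta:\Gamma\acts(X,\mu)$ with $\cR_\beta=\cR_\alpha$.

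Equivalently, every ergodic treeable pmp equivalence relation of cost $n$ is generated by a free mixing pmp action of $\Gamma$.
\end{thm}

Together with \cite{CGMT}, this says that the free ergodic actions of $\Gamma$ and of $\bF_n$ give the same equivalence relations, and hence the same group measure space factors. It also says that every free ergodic action of $\Gamma$ is orbit equivalent to a mixing one. For instance, the orbits of a rank three free subgroup of $\mathrm{SL}_2(\bZ)$ on the torus are the orbits of a free mixing action of the genus two surface group. So are the orbits of $\bF_3$ on its profinite completion. The proof also applies, as a degenerate case, to free groups of finite rank, the setting in which Tucker-Drob's question was posed.

The construction is relative to a subgroup and can be iterated. Let $G$ be the fundamental group of a connected complex. Let $\Sigma$ be a compact connected surface with nonempty boundary and $d=-\chi(\Sigma)>0$, and glue each boundary circle of $\Sigma$ to the complex along a loop of infinite order. We call the fundamental group of the result a \textbf{surface extension} of $G$ of \textbf{weight} $d$, and we call $G*\bF_d$ the \textbf{free extension} of weight $d$. A \textbf{surface tower} of \textbf{rank} $n$ is a group obtained from $\bZ$ by finitely many such extensions, of total weight $n-1$. Cutting along a nonseparating simple closed curve exhibits each group in Theorem~\ref{thm:main} as a surface extension of $\bZ$. Other examples are the branched surface groups of \cite{Gab05} and the fundamental groups of Sela's hyperbolic $\omega$-residually free towers (see \cite{BTW07}).

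\begin{thm}\label{thm:relative}
Let $\Gamma$ be a surface or free extension of weight $d$ of a countable group $G$. Let $\alpha$ be a free pmp action of $G*\bF_d$ whose restriction to $G$ is ergodic. The free actions of $\Gamma$ that agree with $\alpha$ on $G$ and generate $\cR_\alpha$ form a nonempty Polish space in the uniform topology. In a generic such action, every element that is not conjugate into $G$ is weakly mixing.
\end{thm}

\begin{thm}\label{thm:dense}
Let $\Gamma$ be a surface tower of rank $n$ and let $\cR$ be an ergodic treeable pmp equivalence relation of cost $n$. The free totally weak mixing actions of $\Gamma$ whose orbit relation is isomorphic to $\cR$ are weakly dense in $A(\Gamma,X,\mu)$. For the groups of Theorem~\ref{thm:main}, the same is true of the mixing ones.
\end{thm}

Moriyama \cite{Mor19} extended Bowen's theorem to free products of infinite abelian groups. We know of no earlier one-ended nonamenable group whose orbit equivalence classes were shown to be weakly dense.

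Here is an outline of the proof. Given an action of $\Gamma$, one obtains a treeing relative to $G$ by deleting the edges that are crossed by a one-ended spanning forest of the dual graph. We run this backwards. We begin with a treeing of the given relation and ask when the deleted edges can be restored. The answer depends only on the \emph{contours} of the treeing, the lines which ought to run around the dual trees. Lines can be reordered by cutting them rarely, as in Dye's theorem. The obstacle is that each edge lies on two contours, so that moving it affects both. We overcome this by copying the wired uniform spanning forest, in which the two contours at an edge are independent, and by keeping this independence exact at every stage. The outcome is Proposition~\ref{prop:lift}, which turns approximate models of an action into exact actions with the prescribed orbits. Mixing is then obtained from a summable sequence of random perturbations.

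Several ingredients come from earlier work. One-ended dual forests are used to produce treeings in \cite{Gab05,CGMT}. Edge sliding is from \cite{MT}, and matching edges according to a partition is the idea behind \cite{Bow15}. From \cite{Wro26} we take the plan of freezing an ergodic subrelation, sliding a sparse pseudorandom set of edges along it, and applying Baire category; see \cite{ADJS} for another use of that argument. Lemma~\ref{lem:sample} is an exact form of the sampling argument in \cite{AW13,TD15}, and Lemma~\ref{lem:marginals} is a perturbative version of Alpern's multiple tower theorem (see \cite{AP08}).

Our method does not settle the following.

\begin{question}
Let $\Gamma$ be an infinite group all of whose free pmp actions are treeable of cost $c$. Is every ergodic treeable pmp equivalence relation of cost $c$ generated by a free action of $\Gamma$?
\end{question}

\section{Preliminaries}

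All probability spaces are standard and nonatomic, and null sets are ignored. A partial isomorphism is a measure-preserving bijection between Borel sets. The uniform metric is $d_u(S,T)=\mu\{x:Sx\ne Tx\}$, and it is complete and separable on each full group $[\cR]$. Rokhlin's lemma, the marker lemma and Dye's theorem \cite{Dye} are used in their standard forms \cite{KM04}.

\subsection{Surface extensions}
From now on $\Gamma$ is an extension of $G$ of weight $d$. In the surface case $\Gamma$ splits as a graph of groups with vertex groups $G$ and $\pi_1\Sigma$ and infinite cyclic edge groups. Cutting $\Sigma$ into a disc along $m=d+1$ disjoint arcs gives a presentation
\[
\Gamma=\langle G,t_1,\dots,t_m\mid g_{2m}u_{2m}\cdots g_1u_1\rangle,
\]
where $g_p\in G$, $u_p\in\{t_1^{\pm1},\dots,t_m^{\pm1}\}$, and each $t_i$ occurs exactly twice. In the free case we put $m=d$. There is then no relator, and everything said below about faces should be ignored.

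Consider a free pmp action of $\Gamma$. An \textbf{edge} is a pair $(y,i)$, thought of as going from $y$ to $t_iy$. Reading the relator from $y$ traces out a \textbf{face}. The edges have total measure $m$ and the faces have total measure $1$. Each edge borders two faces, and this defines the \textbf{dual graph} on the set of faces. Its components correspond to the lifts $\widetilde\Sigma$ of $\Sigma$ to the universal cover, so they are $2m$-regular trees.

Let $\abs\gamma_G$ be the least number of letters $t_i^{\pm1}$ in a word in $G\cup\{t_i^{\pm1}\}$ that represents $\gamma$.

\begin{lemma}\label{lem:geometry}
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\gamma$ is not conjugate into $G$, then $\abs{\gamma^N}_G\to\infty$.
\item For every $R$ there is a finite $Q\subseteq G$ with the following property. Suppose that a word $v_jh_{j-1}\cdots h_1v_1$, with $j\le R$, $v_l\in\{t_i^{\pm1}\}$ and $h_l\in G$, represents an element of $G$, and that no shorter subword of this form does. Then every $h_l$ lies in $Q$.
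\end{enumerate}
\end{lemma}

\begin{proof}
Collapsing the $G$-orbits in a free $\Gamma$-orbit to points gives a graph $\Delta$ in which $\abs\gamma_G$ is a distance. In the free case $\Delta$ is the Bass--Serre tree, and both claims are clear. In the surface case $\Delta$ is a union of connected pieces, one for each lift $\widetilde\Sigma$. The vertices of a piece are the boundary lines of $\widetilde\Sigma$ and its edges are the lifted arcs. The pieces are glued at single vertices in the pattern of the Bass--Serre tree. Hence embedded circuits, and geodesics between two vertices of a piece, stay within one piece.

Claim (i) is clear if $\gamma$ is hyperbolic on the Bass--Serre tree. Otherwise $\gamma$ is conjugate to a nonperipheral element of $\pi_1\Sigma$. Its axis in the dual tree of $\widetilde\Sigma$ then has bounded overlap with the boundary lines. Let $F$ be a face on the axis. A path in the piece from a boundary line touching $F$ to one touching $\gamma^NF$ visits an endpoint of each of the at least $N$ arcs that separate these faces. Each vertex is an endpoint of boundedly many of those arcs, which gives (i).

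In (ii), either the word crosses one edge and returns at once, so that $h_1=1$, or it traces a simple closed curve in some $\widetilde\Sigma$ made of $j$ arcs and $j$ boundary segments. This curve bounds a union of $f$ faces, and $j=2mf-2(f-1)>f$. So each $h_l$ is a product of at most $2mR$ of the elements $g_p^{\pm1}$.
\end{proof}

\subsection{Frames and edge slidings}
Let $\cR_0\subseteq\cR$ be pmp equivalence relations. Let $\tau=(\tau_1,\dots,\tau_m)$ be partial isomorphisms with graphs in $\cR$ and $\sum_i\mu(\dom\tau_i)=d$. The \textbf{edges} of $\tau$ are the triples $(x,i,\tau_ix)$. They define a graph, possibly with loops and multiple edges, on the set of $\cR_0$-classes. We call $\tau$ a \textbf{frame} for $\cR$ over $\cR_0$ if this graph is a forest whose components are the $\cR$-classes. In that case $\cR$ is freely generated by $\cR_0$ and $\tau$, so a cocycle on $\cR_0$ extends uniquely to $\cR$ with arbitrarily prescribed values on the edges of $\tau$.

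Two frames are \textbf{slides} of each other if they define the same forest. Their edges then correspond under a measure-preserving bijection. If we slide repeatedly, and the measures of the sets of moved edges are summable, then by Borel--Cantelli the limit is again a slide.

\begin{lemma}\label{lem:slide}
Suppose that $\cR_0$ is ergodic and $\tau$ is a frame. For each $i$ let $(A_{i,k})_k$ and $(B_{i,k})_k$ be two countable families of pairwise disjoint sets, with $\mu(A_{i,k})=\mu(B_{i,k})$ and $\sum_{i,k}\mu(A_{i,k})=d$. Then $\tau$ has a slide $\tau'$ with $\tau'_iA_{i,k}=B_{i,k}$ which retains every edge of $\tau_i$ that already goes from some $A_{i,k}$ to $B_{i,k}$.
\end{lemma}

\begin{proof}
Let $A'_{i,k}$ and $B'_{i,k}$ be the parts not used by the retained edges. Divide the remaining edges into families of measures $\mu(A'_{i,k})$. By ergodicity, the origins of the family indexed by $(i,k)$ can be moved bijectively onto $A'_{i,k}$, and its termini onto $B'_{i,k}$, without leaving their $\cR_0$-classes.
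\end{proof}

We need the following result from \cite{CMT16}: a locally finite acyclic Borel graph in which no component has zero or two ends has, off a null set, a Borel spanning subforest all of whose components are one-ended. The next lemma is essentially the argument of \cite{Gab05,CGMT}.

\begin{lemma}\label{lem:dual}
Let $\beta$ be a free pmp action of $\Gamma$. Every Borel subforest of the dual graph with finite components extends to a one-ended Borel spanning forest. Such a spanning forest has measure $1$, and the edges which it does not cross form a frame for $\cR_\beta$ over $\cR_{\beta|G}$.
\end{lemma}

\begin{proof}
Contracting the finite components leaves a locally finite forest with all degrees at least four, to which the quoted result applies. Orient a one-ended spanning forest towards its ends. Each face has exactly one outgoing edge, so the forest has measure $1$ and the other edges have measure $d$. The $2$-complex of an orbit, with the $G$-orbits collapsed to points, is simply connected. Since each face has finitely many descendants, this complex is built from the graph of uncrossed edges by successively adding a face together with its outgoing edge. These steps do not change the homotopy type, so that graph is a tree.
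\end{proof}

\subsection{Exact labelings}

\begin{lemma}\label{lem:sample}
Let $P$ be a finite nonatomic standard measure space with a countable partition, and attach to each cell a probability distribution on a countable set. Consider countably many finite tuples $(f_1,\dots,f_j)$ of measure-preserving injections into $P$, the maps in a tuple having a common domain. Assume that $f_1(\omega),\dots,f_j(\omega)$ are always distinct, that each $f_l$ takes values in one cell, and that each point of $P$ is in the range of only finitely many of the maps. Then there is a function $\xi$ on $P$, with the prescribed distribution on each cell, such that for every tuple the functions $\xi\circ f_l$ are independent and have the prescribed distributions.
\end{lemma}

\begin{proof}
The graph joining $f_l(\omega)$ to $f_{l'}(\omega)$ for $l\neq l'$ is locally finite, so it has a countable proper Borel coloring \cite{KST99}. We define $\xi$ one color at a time. The \emph{record} of a point consists of its cell, its color, the maps whose range contains it, the colors of its companions in the corresponding tuples, and the values of $\xi$ at those companions that have a smaller color. There are countably many records. On the set of points with a given record, choose $\xi$ with the prescribed distribution. Now fix a tuple, condition on the colors of its entries, and order the entries by color. Given the values of $\xi$ at the earlier entries, the next entry ranges over a union of record classes. Its value therefore has the prescribed conditional distribution.
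\end{proof}

\begin{lemma}\label{lem:marginals}
Let $\nu$ be a stationary process on a countable alphabet. Suppose that some symbol $o$ occurs almost surely and that $\nu(oo)>0$. Let $T_n$ be aperiodic pmp transformations of $X$, and let $\lambda_n$ be labelings of $X$ such that the finite-dimensional distributions of $(\lambda_n\circ T_n^j)_j$ converge to those of $\nu$. Then $\lambda_n$ can be changed on a set of measure $o(1)$ so that $(\lambda_n,\lambda_n\circ T_n)$ has exactly the distribution of two consecutive symbols of $\nu$.
\end{lemma}

\begin{proof}
Let $v$ range over the words that begin with $o$ and contain no other $o$, and put $s_v=\nu(vo)$. Then $\sum_v\abs vs_v=1$ and $s_o>0$, and the numbers $s_v$ determine the distribution of two consecutive symbols.

Fix an aperiodic $T$. A \emph{packing} is a Borel family of disjoint orbit intervals, each carrying a word $v\ne o$ of its length, in which each $v$ has frequency $f_v\le s_v$. It defines a labeling of $X$, with the uncovered points labeled $o$. Its \emph{deficit} is $D=\sum_{v\neq o}\abs v(s_v-f_v)$. A packing of deficit zero gives the required distribution.

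Suppose that a packing uses finitely many words and that $D>0$. Take a Rokhlin tower of large height $N$ with very small complement. The packing covers at most $1-s_o$ of $X$. So we can choose a subtower of measure $D$ of which at most $(1-s_o)D$, up to a small error, is covered. Erase the intervals that meet this subtower. For each $v$ in a large finite set, take a part of its base of measure $\abs v(s_v-f_v)/N$, and put $\lfloor N/\abs v\rfloor$ copies of $v$ into each column over that part. With the errors small enough, the new packing has deficit at most $(1-s_o/2)D$ and differs from the old one on a set of measure at most $2D$. Iterating and applying Borel--Cantelli, we reach deficit zero after changes of total measure at most $4D/s_o$.

Finally, take the occurrences in $\lambda_n$ of words $v\ne o$ followed by $o$, for $v$ in a slowly growing finite set, and thin them to frequency at most $s_v$. This gives packings of deficit $o(1)$ whose labelings agree with $\lambda_n$ off a set of measure $o(1)$.
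\end{proof}

\subsection{Asymptotic equivariance}
Let $\psi_n:X\to W$ be measure-preserving maps. We say that they \textbf{asymptotically intertwine} partial isomorphisms $\theta_n$ of $X$ with a partial isomorphism $\theta$ of $W$ if
\[
\mu\bigl(\theta_n\psi_n^{-1}A\mathbin\triangle\psi_n^{-1}\theta A\bigr)\to0\qquad\text{for all measurable }A\subseteq W.
\]
This property passes to inverses and compositions. Given actions $\beta_n$ on $X$ and an action of the same group on $W$, we call $\psi_n$ \textbf{asymptotically equivariant} if it holds for each group element. Such maps exist precisely when the action on $W$ is a weak limit of conjugates of the $\beta_n$.

Let $\beta$ be a free action on $X$ and let $Y$ be a Bernoulli shift of the same group. Lemma~\ref{lem:sample} provides labels on $X$ that are independent and identically distributed on any given finite window, and independent of any given finite partition. Letting the window and the partition grow, we recover a fact from \cite{AW13,TD15}: there are maps
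\begin{equation}\label{eq:AW}
\psi_n:X\to Y\times X\qquad\text{with}\qquad\mu\bigl(A\mathbin\triangle\psi_n^{-1}(Y\times A)\bigr)\to0\text{ for all }A,
\end{equation}
which are asymptotically equivariant from $\beta$ to the product action.

\section{Closing the faces}\label{sec:close}

In this section and the next we fix pmp equivalence relations $\cR_0\subseteq\cR$ on $(X,\mu)$ such that $\cR_0$ is ergodic and $\cR$ has a frame over $\cR_0$. For a free action $\alpha$ of $G$ generating $\cR_0$, let $\cA(\alpha)$ be the set of free actions of $\Gamma$ that extend $\alpha$ and generate $\cR$. Let $\cA$ be the union of the sets $\cA(\alpha)$. An action $\beta$ \textbf{contains} a frame $\tau$ if $\beta(t_i)$ extends $\tau_i$ for each $i$.

\subsection{Contours}
A free action of $G$ on $X$ already determines the pieces from which faces are to be assembled. A \textbf{half-edge} is a pair $(x,u)$ with $u\in\{t_i^{\pm1}\}$. An edge $(x,i,x')$ pairs the half-edges $(x,t_i)$ and $(x',t_i^{-1})$. A \textbf{corner} of \textbf{type} $p\in\bZ/2m$ is a pair $(x,p)$. It has two \textbf{ends}, attached to the half-edges $(x,u_p^{-1})$ and $(g_px,u_{p+1})$.

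Each half-edge carries exactly two ends. Stringing corners together at half-edges produces the \textbf{boundary lines}. Consider a boundary circle of $\Sigma$, attached along $b\in G$. The boundary lines over it are divided into \textbf{blocks} indexed by $x\in X$. The block of $x$ is a fixed finite list of corners $(gx,p)$, and it is followed by the block of $bx$. Since $b$ has infinite order, boundary lines never close up.

An edge with label $i$ has two \textbf{sides}, one for each $p$ with $u_p=t_i^{\pm1}$. That side connects a corner of type $p-1$ at one half of the edge to a corner of type $p$ at the other half. A pairing of all half-edges into edges defines an action of $\Gamma$ exactly when following sides always closes up after $2m$ corners.

Given a frame, call its edges and their halves \textbf{solid}, and call the other half-edges \textbf{open}. Join two corners by a \textbf{link} if they share an open half-edge or are connected by a side of a solid edge. Each corner has one link at each end. The components of the resulting graph are the \textbf{contours}. Between two consecutive solid edges a contour runs along a boundary line, so these edges are distinct. A contour therefore follows a reduced path in the forest of the frame and crosses no edge twice. In particular,
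\begin{equation}\label{eq:distinct}
\text{the two corners at a solid half-edge lie on different contours.}
\end{equation}

We now fix a model. Let $Y=[0,1]^\Gamma$ be the Bernoulli shift. Let $\fF$ be the wired uniform spanning forest of its dual graph, sampled independently on the different components. Wilson's algorithm rooted at infinity realizes $\fF$ as an equivariant function of the labels \cite{BLPS,GL09}. We use these properties of the wired forest on a regular tree of degree at least four \cite{Hag98,BLPS}:
\begin{enumerate}[label=(W\arabic*)]
\item Every component is one-ended.
\item Given that an edge is absent, the restrictions of the forest to the two sides of that edge are independent.
\item Any two given edges are both absent with positive probability.
\end{enumerate}
By Lemma~\ref{lem:dual}, the edges not crossed by $\fF$ form a frame $\tau^Y$. (In the free case $\tau^Y$ consists of all edges.) The corners of a face and of all its descendants form an interval in a contour, running from one half of the outgoing edge of that face to the other. This follows by induction on the number of descendants. Hence each contour of $\tau^Y$ is a bi-infinite line consisting of all the corners of one component of $\fF$.

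Let $Z$ be the factor of the space of corners of $Y$ that remembers the type of a corner and the component of $\fF$ containing its face, as a rooted subtree of the labeled $2m$-regular tree. Links and contours descend to $Z$. Contours are still bi-infinite lines there, because no nontrivial element of $\pi_1\Sigma$ preserves a one-ended subtree.

\begin{lemma}\label{lem:fill}
Let $\alpha$ be a free action of $G$ generating $\cR_0$ and let $\tau$ be a frame. Suppose that $\pi$ is a measure-preserving map from the corners of $X$ to $Z$ which preserves types, the solid or open status of each end, and the link at each end. Then some $\beta\in\cA(\alpha)$ contains $\tau$.
\end{lemma}

\begin{proof}
The map $\pi$ is a covering of $2$-regular graphs, so it maps each contour bijectively onto a contour of $Z$. In the model, the open half-edges on a contour are paired with each other into edges, and every face with a corner on the contour has all its corners there. Transport this pairing back to $X$, one contour at a time. Now all half-edges are paired and all faces close up, so we have an action $\beta$ of $\Gamma$ that extends $\alpha$ and $\tau$.

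The two halves of a new edge are joined by a finite piece of contour. Thus $\beta(t_i)\in[\cR]$, and $\cR_\beta=\cR$. The word read along that piece equals $t_i$ in $\Gamma$, because it does so in the free action on $Y$. Let $\zeta:\cR\to\Gamma$ be the cocycle with $\zeta(\alpha(g)x,x)=g$ and $\zeta(\tau_ix,x)=t_i$. It follows that $\zeta(\beta(\gamma)x,x)=\gamma$ for all $\gamma$, so $\beta$ is free.
\end{proof}

\subsection{Towers}
A \textbf{tower} is a countable partition $\cP$ of $Z$ together with a set of solid links, called \textbf{cuts}, such that:
\begin{itemize}
\item removing the cuts breaks the contours into finite intervals, called \textbf{passes};
\item the cell of a corner determines its type, whether each of its links is open, cut or neither, and the cell of its neighbor across each uncut link;
\item distinct corners of a pass lie in distinct cells.
\end{itemize}
The \textbf{name} of a pass is the path of cells that it visits. Every contour has infinitely many solid links. By the marker lemma there are thus cut sets of arbitrarily small measure, and for each of them any countable partition can be refined to a tower. So for every $\eps>0$ there is a sequence of towers $\cP_k$, increasing as partitions and separating points, whose cut sets have total measure less than $\eps$.

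Let $\lambda$ be a type-preserving labeling of the corners of $X$ by cells of $\cP$. We call $\lambda$ \textbf{exact} if, for every letter $u$, the pair of labels at the half-edge $(x,u)$ has the same distribution as in $Y$. An exact labeling declares each half-edge solid or open, and the two labels at an open half-edge are neighboring cells. The \textbf{signature} of a half-edge declared solid records, for each side, either that this side is a cut or the two cells that it ought to connect. An edge of a frame is \textbf{correct} if both its halves are declared solid and have the same signature.

\begin{lemma}\label{lem:complete}
Let $(\cP_k)_{k\ge1}$ and $\eps$ be as above, and let $\alpha$ be a free action of $G$ generating $\cR_0$. Let $\lambda_1$ be an exact $\cP_1$-labeling and let $\tau$ be a frame. Then some $\beta\in\cA(\alpha)$ contains a slide of $\tau$ which retains the correct edges of $\tau$, except for a set of measure less than $\eps$.
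\end{lemma}

\begin{proof}
In $Y$ all solid edges are correct. So for any exact labeling, the signatures of the half-edges $(x,t_i)$ and those of the half-edges $(x,t_i^{-1})$ are equally distributed, and there is room for edges of total measure $d$. By Lemma~\ref{lem:slide} we can therefore slide a frame, retaining its correct edges, so that all of its edges become correct. Its solid half-edges are then exactly the declared ones. Do this for $\lambda_1$ and $\tau$.

Suppose that $\lambda_k$ is exact and that all edges of the current frame are correct for it. The cuts declared by $\lambda_k$ break the contours of $X$ into finite passes, and these have the same distribution of $\cP_k$-names as the passes of $Z$. To each pass in $X$ we assign a list of $\cP_{k+1}$-labels, distributed like the labels along a random pass of $Z$ with the same $\cP_k$-name. Represent each pass by one of its corners, chosen according to its name. The two passes at a solid half-edge are distinct by \eqref{eq:distinct}, and each pass meets finitely many half-edges. So by Lemma~\ref{lem:sample} we can make the assignment in such a way that, conditionally on the letter of a solid half-edge and on its two $\lambda_k$-labels, the lists of its two passes are independent and have the prescribed distributions.

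The resulting labeling $\lambda_{k+1}$ refines $\lambda_k$, and we claim that it is exact. The two corners at an open half-edge lie in one pass, so their labels have the right joint distribution. At solid half-edges the model distribution is a product, by (W2). The $\lambda_k$-labels have this product distribution and have been refined in a conditionally independent way, so the claim holds there too.

An edge with no side cut by $\lambda_k$ is still correct for $\lambda_{k+1}$, since each of its sides lies inside a pass. Slide the other edges to make them correct, and continue. The moved edges have total measure less than $\eps$, so the frames converge to a slide of $\tau$.

The labelings $\lambda_k$ define a measure-preserving map $\pi$ from the corners of $X$ to $Z$, which preserves types and statuses. By Borel--Cantelli, almost every link of the limit frame is present and uncut at all large stages. Hence $\pi$ preserves links, and Lemma~\ref{lem:fill} applies.
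\end{proof}

We can now pass from approximate models to exact actions.

\begin{prop}\label{prop:lift}
Let $\widetilde Y\to Y$ be an extension of pmp actions of $\Gamma$, and let $\tilde\tau$ be the lift of $\tau^Y$. Let $\alpha_n$ be free actions of $G$ generating $\cR_0$, let $\tau^n$ be frames, and let $\psi_n:X\to\widetilde Y$ be asymptotically $G$-equivariant. Then there are $\beta_n\in\cA(\alpha_n)$, each containing a slide of $\tau^n$, for which $\psi_n$ is asymptotically $\Gamma$-equivariant.

Suppose in addition that $E$ is a set of edges of $\tilde\tau$, and that $\psi_n$ asymptotically intertwines the restriction of $\tau^n$ to $\psi_n^{-1}E$ with the restriction of $\tilde\tau$ to $E$. Then $\beta_n$ can be chosen to contain all but $o(1)$ of these edges of $\tau^n$.
\end{prop}

\begin{proof}
Let $\cQ$ be a finite partition of $\widetilde Y$. By Lemma~\ref{lem:slide}, we can slide $\tau^n$ so that its $i$-th map sends $\psi_n^{-1}(Q\cap\dom\tilde\tau_i)$ onto $\psi_n^{-1}(\tilde\tau_iQ)$ for each $Q\in\cQ$. This retains all but $o(1)$ of the edges over $E$. Refining $\cQ$ slowly with $n$, we may therefore assume that $\psi_n$ asymptotically intertwines the whole of $\tau^n$ with $\tilde\tau$, and that their domains correspond exactly. In the free case $\tau^n$ is now an action, and we are done.

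In the surface case fix $\eps>0$ and towers $\cP_k$ as above. Pull the $\cP_1$-labels back to the corners of $X$ by $\psi_n$. Consider a boundary circle attached along $b$, and regard the list of labels in a block as one symbol. The resulting process along $\alpha_n(b)$ converges in distribution to the corresponding process $\nu$ in $Y$.

By (W3), some symbol $o$ of positive probability declares both half-edges that bound its block to be solid. By (W2), two consecutive blocks are independent given that the half-edge between them is solid. Hence $\nu(oo)>0$. Also $o$ occurs almost surely, since $b$ acts ergodically on $Y$. Apply Lemma~\ref{lem:marginals} to each boundary circle. Every corner lies in exactly one block, and the two corners at a half-edge lie in the same block or in consecutive blocks. So we obtain exact labelings, which differ from the pulled-back ones on sets of measure $o(1)$.

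All but $o(1)$ of the edges of $\tau^n$ are correct for these labelings. Lemma~\ref{lem:complete} gives actions in $\cA(\alpha_n)$ that contain a slide of $\tau^n$ and all but $\eps+o(1)$ of its edges. Letting $\eps$ tend to zero slowly, we get actions $\beta_n$ for which the loss is $o(1)$. Finally, $\widetilde Y$ is a countable union of sets on each of which $t_i$ is given by a fixed word in $G$ and $\tilde\tau$, a word equal to $t_i$ in $\Gamma$. Thus $\psi_n$ asymptotically intertwines $\beta_n(t_i)$ with $t_i$.
\end{proof}

\section{Perturbations and mixing}

For actions $\beta$ and $\beta'$ of $\Gamma$ on $X$, put
\[
\dist(\beta,\beta')=\sum_id_u\bigl(\beta(t_i),\beta'(t_i)\bigr),\qquad
\cor_\beta(\gamma;A,B)=\mu(\beta(\gamma)A\cap B)-\mu(A)\mu(B).
\]
A uniform limit of free actions inside $[\cR]$ is free, but it need not generate $\cR$. To control this, for an equivalence relation $\cS\supseteq\cR_0$ we put
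\[
\ell(\beta,\cS)=\sum_i\mu\{x:(x,\beta(t_i)x)\notin\cS\}.
\]
For each $\eta>0$, fix a finite list of words in $G$ and $\tau^Y$ such that all edges of $Y$, except for a set of measure less than $\eta$, have their endpoints joined by a path spelling one of these words. Let $C(\eta)\geq1$ bound the total number of letters from $\tau^Y$ in the list. We say that $\beta'$ \textbf{$\eta$-recovers} $\beta$ if
\[
\ell(\beta,\cS)\le\eta+C(\eta)\,\ell(\beta',\cS)\qquad\text{for all }\cS\supseteq\cR_0.
\]
The point is that $C(\eta)$ depends only on the model.

\begin{lemma}\label{lem:inside}
Let $\beta\in\cA$ and let $\psi_n:X\to Y$ be asymptotically equivariant. Then $\beta$ contains frames $\tau^n$ that $\psi_n$ asymptotically intertwines with $\tau^Y$. For each $\eta>0$ and all large $n$, every $\beta'\in\cA$ that contains a slide of $\tau^n$ will $\eta$-recover $\beta$.
\end{lemma}

\begin{proof}
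The edges of $\fF$ whose initial face has at most $M$ descendants form a forest with bounded components, and these forests exhaust $\fF$ as $M\to\infty$. Pull such a forest back by $\psi_n$ to the dual graph of $\beta$. After deleting a set of measure $o(1)$, it has bounded components. Extend it by Lemma~\ref{lem:dual} to a one-ended spanning forest. Both this forest and $\psi_n^{-1}\fF$ have measure $1$. So if $M$ grows slowly with $n$, they differ by $o(1)$. Let $\tau^n$ be the complementary frame.

For large $n$, the list of words chosen for $\eta$ expresses the edges of $\beta$ in terms of $G$ and $\tau^n$, off a set of measure less than $\eta$. An edge of $\tau^n$ lies in $\cS$ if and only if the corresponding edge of a slide does. So the edges of $\tau^n$ outside $\cS$ have measure at most $\ell(\beta',\cS)$. Each letter in the list loses at most this much.
\end{proof}

\subsection{Randomizing the solid edges}
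For $y\in Y$, let $L(y,\gamma)$ be the number of solid edges on the reduced path from $y$ to $\gamma y$. For $0<\eps<1$ put $\rho_\eps(\gamma)=\int(1-\eps)^{L(y,\gamma)}\,dy$. Then
\[
\rho_\eps(\gamma)\le(1-\eps)^{\abs\gamma_G},\qquad\lim_{\eps\to0}\rho_\eps(\gamma)=1.
\]

\begin{prop}\label{prop:damp}
For every $\beta\in\cA(\alpha)$ and $0<\eps<1$ there are $\beta_n\in\cA(\alpha)$ such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\cor_{\beta_n}(\gamma;A,B)\to\rho_\eps(\gamma)\cor_\beta(\gamma;A,B)$ for all $\gamma$, $A$ and $B$;
\item $\limsup_n\dist(\beta_n,\beta)\le\sum_i(1-\rho_\eps(t_i))$;
\item for each $\eta>0$, the action $\beta_n$ $\eta$-recovers $\beta$ when $n$ is large.
\end{enumerate}
\end{prop}

\begin{proof}
Identify $X$ with $\bR/\bZ$. Use a second Bernoulli shift $Y'$ to mark each edge independently with probability $\eps$, and to attach to it an independent uniformly random rotation of $X$. Define a cocycle over $Y\times Y'$ as follows. An element $g\in G$ acts on $X$ by $\alpha(g)$. A solid edge with label $i$ acts by $\beta(t_i)$, followed by its rotation if the edge is marked. Since the solid edges form a frame, this determines a skew product action of $\Gamma$ on $\widetilde Y=Y\times Y'\times X$.

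If the reduced path from $y$ to $\gamma y$ contains no marked edge, then $\gamma$ acts on the fiber by $\beta(\gamma)$. Otherwise, condition on everything except one rotation on the path. The image of $x$ is then uniformly distributed, whatever $x$ is. So in $\widetilde Y$, the correlation of the preimages of $A$ and $B$ is $\rho_\eps(\gamma)\cor_\beta(\gamma;A,B)$.

Take maps $\psi_n:X\to Y\times Y'\times X$ as in \eqref{eq:AW} for the product action, and take $\tau^n$ from Lemma~\ref{lem:inside}. The skew product agrees with the product action on $G$ and on the set $E$ of unmarked solid edges. So Proposition~\ref{prop:lift} applies to the skew product and gives actions $\beta_n$. Asymptotic equivariance gives (a), and Lemma~\ref{lem:inside} gives (c).

The path from $y$ to $t_iy$ is unmarked on a set of measure $\rho_\eps(t_i)$. For all but $o(1)$ of the points $x$ in the $\psi_n$-preimage of this set, the same word is defined at $x$ using edges common to $\beta$ and $\beta_n$. At such points $\beta_n(t_i)x=\beta(t_i)x$, which gives (b).
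\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relative}]
Take $\cR_0=\cR_{\alpha|G}$ and $\cR=\cR_\alpha$. The generators of $\bF_d$ form a frame, with $\tau_m$ empty in the surface case. The restriction of $Y$ to $G$ is a Bernoulli shift, so \eqref{eq:AW} and Proposition~\ref{prop:lift} show that $\cA(\alpha|G)$ is nonempty. Inside $[\cR]^m$, satisfying the relator and being free are closed conditions, and generating $\cR$ is a $G_\delta$ condition. Thus $\cA(\alpha|G)$ is Polish.

Fix $\gamma$ not conjugate into $G$, a number $\eta>0$, and a finite family $\cD$ of sets. Consider the actions $\beta$ such that, for some $N\geq1$, we have $\abs{\cor_\beta(\gamma^N;A,B)}<\eta$ for all $A,B\in\cD$. They form an open set. It is dense by Proposition~\ref{prop:damp}: first choose $\eps$ small, and then use Lemma~\ref{lem:geometry}(i) to choose $N$ with $\rho_\eps(\gamma^N)<\eta$. Intersect these sets over all such $\gamma$, all rational $\eta$, and all finite subfamilies of a countable dense family of sets. In the intersection each such $\gamma$ is mixing along some sequence of powers, hence weakly mixing.
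\end{proof}

\subsection{Shuffling the cyclic subgroup}
Proposition~\ref{prop:damp} does nothing for long elements with few letters $t_i$. To reach them we must also perturb the action of $G$. In this subsection $G=\langle c\rangle$ is infinite cyclic.

\begin{lemma}\label{lem:stable}
For every $\delta>0$ there is $\kappa>0$ with the following property. Let $\beta\in\cA$, let $S$ be a transformation generating $\cR_0$ with $d_u(S,\beta(c))\le\kappa$, and let $\eta>0$. Then there is $\beta'\in\cA$ with $\beta'(c)=S$ and $\dist(\beta,\beta')<\delta$ which $\eta$-recovers $\beta$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $(\beta^n,S_n,\eta_n)$ with $d_u(S_n,\beta^n(c))\to0$. For each $n$, apply \eqref{eq:AW} and Lemma~\ref{lem:inside} to $\beta^n$, and select one map $\psi_n$ and one frame $\tau^n$ from the resulting sequences. Select them so far out that the recovery statement holds for $\eta_n$, that $(\psi_n)$ is asymptotically equivariant for $(\beta^n)$, and that it asymptotically intertwines $\tau^n$ with $\tau^Y$.

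The maps $\psi_n$ also asymptotically intertwine $S_n$ with $c$. Proposition~\ref{prop:lift}, with $E$ the set of all solid edges, gives actions that extend $S_n$, contain a slide of $\tau^n$, and contain all but $o(1)$ of $\tau^n$. They $\eta_n$-recover $\beta^n$. Their distance from $\beta^n$ tends to zero, since up to any given error both actions express the $t_i$ by the same finitely many words. This is a contradiction.
\end{proof}

For each $\gamma\in\Gamma$ fix a word $w_\gamma=c^{j_k}v_k\cdots c^{j_1}v_1c^{j_0}$ representing it, with $v_l\in\{t_i^{\pm1}\}$ and $k=\abs\gamma_G$. Put $\norm\gamma=\sum_l\abs{j_l}$. Given $\beta$, let $w_\gamma(S)$ be the transformation obtained by substituting $S$ for $c$ and $\beta(t_i)$ for $t_i$. The order of the quantifiers in the next lemma is essential.

\begin{lemma}\label{lem:shuffle}
Let $\beta\in\cA$, $T_0\in[\cR_0]$, $0<\kappa<1$ and $R,\eta>0$, and let $\cD$ be a finite family of sets. There is $M$ such that, for every finite $K\subseteq\Gamma$, some transformation $S$ generating $\cR_0$ satisfies:
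\begin{enumerate}[label=\textup{(\alph*)}]
\item $d_u(S,\beta(c))\le\kappa$;
\item $T_0x\in\{S^jx:\abs j\le M\}$ off a set of measure less than $\eta$;
\item for all $A,B\in\cD$ and all $\gamma\in K$ with $\abs\gamma_G\le R$,
\[
\bigl|\mu(w_\gamma(S)A\cap B)-\mu(A)\mu(B)-(1-\kappa)^{\norm\gamma}\cor_\beta(\gamma;A,B)\bigr|<\eta.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We first define a random reordering of $\bZ$ that depends on a large parameter $J$. Mark each pair of consecutive integers independently with probability $\kappa$, and call each mark \emph{strong} independently with probability $1/J$. The marks cut $\bZ$ into \emph{segments}, and the strong marks gather the segments into finite \emph{groups}. Give each segment an independent uniform \emph{key} in $[0,1]$, and rearrange the segments of each group in the order of their keys. Let $\sigma$ be the successor map of the new order.

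The distribution of $\sigma^j(0)$ is $(1-\kappa)^{\abs j}\delta_j+\omega_j$, where $\omega_j$ comes from the event that $0$ and $\sigma^j(0)$ lie in different segments. We claim that, in total variation,
\begin{equation}\label{eq:flat}
\sup_j\norm{\omega_j*\delta_1-\omega_j}\to0\qquad\text{as }J\to\infty.
\end{equation}
The segment lengths in a group are exchangeable, so the old and new orders play symmetric roles. We may therefore study instead the difference between the new positions of $j$ and $0$, on the event that they lie in different segments. Condition on everything except the keys of the one-point segments in the group of $j$, other than $\{0\}$ and $\{j\}$. The difference is then a constant plus or minus a binomial variable. The number of trials tends to infinity in probability, uniformly in $j$. The success probability is the key of the segment of $j$ if $0$ lies in another group, and is the distance between the two keys otherwise. This proves \eqref{eq:flat}.

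Now consider the product action on $Y\times X$. Reorder each $c$-orbit in this way, using the Bernoulli labels on that orbit, and let $\widetilde S$ be the new successor map. We show that for large $J$, the estimate in (c) holds for $\widetilde S$ simultaneously for \emph{all} $\gamma$ with $\abs\gamma_G\le R$.

Along the path of $w_\gamma(\widetilde S)$, each exponent $j_l$ is replaced by a displacement $j'_l$ distributed like $\sigma^{j_l}(0)$. These displacements are independent of each other and of $x$ as long as the path enters new $c$-orbits. So the path can be coupled with one having independent displacements, and the two agree unless the latter revisits a $c$-orbit. At a first revisit, Lemma~\ref{lem:geometry}(ii) bounds the displacements inside the loop by a constant $q$ depending only on $R$. One of these displacements satisfies $j_l'\neq j_l$, because $w_\gamma$ has the least possible number of letters $t_i^{\pm1}$. A revisit thus has probability at most $R\sup_j\omega_j([-q,q])$, which tends to zero by \eqref{eq:flat}.

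Write $U$ and $V_l$ for the operators of composition with $\beta(c)$ and $\beta(v_l)$ on $L^2_0(X)$. Put
\[
\Omega_j=\sum_a\omega_j(a)U^a,\qquad P_j=(1-\kappa)^{\abs j}U^j+\Omega_j.
\]
Let $f=\ind_A-\mu(A)$ and $h=\ind_B-\mu(B)$. With independent displacements, the correlation is $\langle f,P_{j_0}V_1P_{j_1}\cdots V_kP_{j_k}h\rangle$. By telescoping, it differs from $(1-\kappa)^{\norm\gamma}\cor_\beta(\gamma;A,B)$ by at most
\[
\sum_{l=0}^k\norm{\Omega_{j_l}h_l}_2,\qquad h_l=(1-\kappa)^{\abs{j_{l+1}}+\dots+\abs{j_k}}\,V_{l+1}U^{j_{l+1}}\cdots V_kU^{j_k}h.
\]
For $k\le R$ the vectors $h_l$ range over a relatively compact set, since only finitely many of them have norm above any given threshold. The operators $\Omega_j$ are contractions, and coboundaries are dense in $L^2_0(X)$ because $\beta(c)$ is ergodic. So \eqref{eq:flat} shows that the sum tends to zero uniformly in $\gamma$. Fix $J$ so that the total error is less than $\eta/2$.

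The map $\widetilde S$ has the same orbits as $c$. Hence there is $M$ such that (b) holds for $\widetilde S$ and the lift of $T_0$, with error less than $\eta/2$.

Finally, take $\psi_n$ as in \eqref{eq:AW}. Reorder the orbits of $\beta(c)$ by the same rule, using the labels pulled back by $\psi_n$ and breaking ties by the old order. Groups are finite by ergodicity, so the successor map $S_n$ generates $\cR_0$, and it satisfies (a). The rule almost surely consults only finitely many labels, so $\psi_n$ asymptotically intertwines $S_n$ with $\widetilde S$. Given $K$, we take $S=S_n$ with $n$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\Gamma$ as a surface extension of $G=\langle c\rangle$ of weight $n-1$, and put $\cR=\cR_\alpha$. By \cite[Theorem~1.3]{MT}, the relation $\cR$ is generated by a free action of $\bF_n$ whose generators are ergodic. Let $\cR_0$ be the relation of the first generator. The other generators form a frame, and $\cA\ne\emptyset$ by Theorem~\ref{thm:relative}. Fix any $\beta_1\in\cA$ and any $\delta_1>0$, and put $T_0=\beta_1(c)$. Let $\cD_k$ be increasing finite families of sets whose union is dense in the measure algebra.

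We construct actions $\beta_k\in\cA$ and numbers $\delta_k>0$. As soon as $\delta_k$ is known, and before $\beta_k$ is, we choose:
\begin{itemize}
\item $\eps_k$ with $\sum_i(1-\rho_{\eps_k}(t_i))<\delta_k$;
\item $R_k\ge k$ with $(1-\eps_k)^{R_k}<2^{-k}$;
\item $\kappa_k<\min(\delta_k,1)$ as in Lemma~\ref{lem:stable}, applied to $\min(\delta_k,2^{-k}/R_k)$;
\item a finite set $K_k\supseteq K_{k-1}$ containing all $\gamma$ with $\abs\gamma_G\le R_k$ and $(1-\kappa_k)^{\norm\gamma}\ge2^{-k}$.
\end{itemize}

Suppose that $\beta_k$ and $\delta_k$ are given. Since $\beta_k$ generates $\cR$, finitely many words in $\beta_k$ express the edges of $\beta_1$ off a set of measure $2^{-k}$. So there is $D\geq1$ with
\[
\ell(\beta_1,\cS)\le2^{-k}+D\,\ell(\beta_k,\cS)\qquad\text{for all }\cS\supseteq\cR_0.
\]
Put $\eta=2^{-k}/D$, $\eta'=\eta/C(\eta)$ and $D_k=D\,C(\eta)C(\eta')$. Let $M_k$ be given by Lemma~\ref{lem:shuffle} for $\beta_k$, $T_0$, $\kappa_k$, $R_k$, $\cD_k$ and the error $2^{-k}$. Choose $\delta_{k+1}\le\delta_k/2$ with $(D_k+M_k)\delta_{k+1}\le2^{-k}$. This determines $K_{k+1}$.

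Only now do we perturb. Take $S$ from Lemma~\ref{lem:shuffle} for the set $K_{k+1}$. Lemma~\ref{lem:stable} gives $\beta'_k\in\cA$ with $\beta_k'(c)=S$ which $\eta$-recovers $\beta_k$ and satisfies $\dist(\beta_k,\beta'_k)<\min(\delta_k,2^{-k}/R_k)$. Apply Proposition~\ref{prop:damp} to $\beta'_k$ and $\eps_k$. This gives $\beta_{k+1}$ within distance $\delta_k$ of $\beta'_k$, which $\eta'$-recovers $\beta'_k$, and for which the limit in part (a) is attained to within $2^{-k}$ for $\gamma\in K_{k+1}$ and $A,B\in\cD_k$.

The actions $\beta_k$ converge uniformly to a free action $\beta$ inside $[\cR]$, with
\[
d_u(\beta_k(c),\beta(c))\le2\delta_k,\qquad\dist(\beta_k,\beta)\le4\delta_k.
\]
We check that $\beta$ generates $\cR$. By Lemma~\ref{lem:shuffle}(b), the point $T_0x$ lies in the $\beta(c)$-orbit of $x$ off a set of measure $2^{-k}+4M_k\delta_{k+1}$. This tends to zero, so $\cR_0\subseteq\cR_\beta$. The two recovery estimates now give
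\[
\ell(\beta_1,\cR_\beta)\le3\cdot2^{-k}+D_k\,\ell(\beta_{k+1},\cR_\beta)\le3\cdot2^{-k}+4D_k\delta_{k+1}\to0.
\]
Hence $\cR_\beta=\cR$.

It remains to prove mixing. Fix $\gamma\in K_{k+1}$ and $A,B\in\cD_k$, and write $e_l=\abs{\cor_{\beta_l}(\gamma;A,B)}$. If $\abs\gamma_G>R_k$, then $\rho_{\eps_k}(\gamma)<2^{-k}$, and so $e_{k+1}\le2\cdot2^{-k}$. If $\abs\gamma_G\le R_k$, then $\beta'_k(\gamma)$ is within $2^{-k}$ of $w_\gamma(S)$ in the uniform metric, and so
\[
e_{k+1}\le(1-\kappa_k)^{\norm\gamma}e_k+3\cdot2^{-k}.
\]
In both cases $e_{k+1}\le e_k+3\cdot2^{-k}$, and $e_{k+1}\le4\cdot2^{-k}$ if $\gamma\notin K_k$. The first of these inequalities also holds at all later stages. Therefore
\[
\abs{\cor_\beta(\gamma;A,B)}\le7\cdot2^{-k}\qquad\text{for }\gamma\in K_{k+1}\setminus K_k\text{ and }A,B\in\cD_k.
\]
The finite sets $K_k$ exhaust $\Gamma$, so $\beta$ is mixing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
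By \cite{Hjo06} and \cite[Theorem~1.3]{MT}, the relation $\cR$ is generated by a free action of $\bF_n$ with ergodic generators. We prove by induction on the length of the tower that, for any pmp action of $\Gamma$ on a space $W$, there are free totally weak mixing actions $\beta_k$ generating $\cR$ and asymptotically equivariant maps $X\to W$. For $\Gamma=\bZ$, Dye's theorem provides a mixing generator of $\cR$, and its conjugates are weakly dense by Rokhlin's lemma.

Let $\Gamma$ be an extension of weight $d$ of a shorter tower $G$. Let $\cR_0$ be the relation of the first $n-d$ generators, so that the last $d$ generators form a frame. The induction hypothesis, applied to the action of $G$ on $W\times Y$, gives free totally weak mixing actions $\alpha_k$ generating $\cR_0$ and asymptotically $G$-equivariant maps $\psi_k:X\to W\times Y$. Proposition~\ref{prop:lift} gives $\beta_k\in\cA(\alpha_k)$ for which $\psi_k$ is asymptotically $\Gamma$-equivariant. By Theorem~\ref{thm:relative}, after moving $\beta_k$ a distance less than $1/k$ within $\cA(\alpha_k)$, every element not conjugate into $G$ is weakly mixing. The other nontrivial elements are weakly mixing by the choice of $\alpha_k$. This completes the induction.

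For a closed surface group, take $G=\bZ$ and run the proof of Theorem~\ref{thm:main} starting from $\beta_k$, with $\delta_1=1/k$. The resulting mixing actions remain asymptotically equivariant to $W$.
\end{proof}

\begin{remark}
It is essential in Section~\ref{sec:close} that each $t_i$ occurs exactly twice in the relator. This is why contours are lines, and hence why they can be broken into finite passes by a small set of cuts. The hypothesis $G=\bZ$ is used only for the shuffling step. We have not extended that step to general towers, for which we obtain total weak mixing but not mixing.
\end{remark}

\begin{thebibliography}{CGMT21}

\bibitem[AW13]{AW13} M.~Ab\'ert and B.~Weiss. Bernoulli actions are weakly contained in any free action. \emph{Ergodic Theory Dynam. Systems} 33 (2013), 323--333.

\bibitem[AP08]{AP08} S.~Alpern and V.~S. Prasad. MultiTowers, conjugacies and codes: three theorems in ergodic theory, one variation on Rokhlin's Lemma. \emph{Proc. Amer. Math. Soc.} 136 (2008), 4373--4383.

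\bibitem[ADJS26]{ADJS} T.~Amrutam, A.~Dudko, Y.~Jiang, and A.~Skalski. Invariant von Neumann subalgebras of crossed products and tensor products. arXiv:2610.19023.

\bibitem[BLPS01]{BLPS} I.~Benjamini, R.~Lyons, Y.~Peres, and O.~Schramm. Uniform spanning forests. \emph{Ann. Probab.} 29 (2001), 1--65.

\bibitem[Bow15]{Bow15} L.~Bowen. Weak density of orbit equivalence classes of free group actions. \emph{Groups Geom. Dyn.} 9 (2015), 811--830.

\bibitem[BTW07]{BTW07} M.~R. Bridson, M.~Tweedale, and H.~Wilton. Limit groups, positive-genus towers and measure-equivalence. \emph{Ergodic Theory Dynam. Systems} 27 (2007), 703--712.

\bibitem[CGMT21]{CGMT} C.~T. Conley, D.~Gaboriau, A.~S. Marks, and R.~D. Tucker-Drob. One-ended spanning subforests and treeability of groups. arXiv:2104.07431.

\bibitem[CMT16]{CMT16} C.~T. Conley, A.~S. Marks, and R.~D. Tucker-Drob. Brooks' theorem for measurable colorings. \emph{Forum Math. Sigma} 4 (2016), e16.

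\bibitem[Dai]{Dai} W.~Dai. Ph.D. thesis, Theorems 4.2.1 and 4.2.9, as reported in \cite{Wro26}.

\bibitem[Dye59]{Dye} H.~A. Dye. On groups of measure preserving transformations I. \emph{Amer. J. Math.} 81 (1959), 119--159.

\bibitem[Gab00]{Gab00} D.~Gaboriau. Co\^ut des relations d'\'equivalence et des groupes. \emph{Invent. Math.} 139 (2000), 41--98.

\bibitem[Gab05]{Gab05} D.~Gaboriau. Examples of groups that are measure equivalent to the free group. \emph{Ergodic Theory Dynam. Systems} 25 (2005), 1809--1827.

\bibitem[GL09]{GL09} D.~Gaboriau and R.~Lyons. A measurable-group-theoretic solution to von Neumann's problem. \emph{Invent. Math.} 177 (2009), 533--540.

\bibitem[H\"ag98]{Hag98} O.~H\"aggstr\"om. Uniform and minimal essential spanning forests on trees. \emph{Random Structures Algorithms} 12 (1998), 27--50.

\bibitem[Hjo06]{Hjo06} G.~Hjorth. A lemma for cost attained. \emph{Ann. Pure Appl. Logic} 143 (2006), 87--102.

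\bibitem[KM04]{KM04} A.~S. Kechris and B.~D. Miller. \emph{Topics in orbit equivalence}. Lecture Notes in Mathematics 1852, Springer, 2004.

\bibitem[KST99]{KST99} A.~S. Kechris, S.~Solecki, and S.~Todorcevic. Borel chromatic numbers. \emph{Adv. Math.} 141 (1999), 1--44.

\bibitem[MT]{MT} B.~D. Miller and A.~Tserunyan. Edge sliding and ergodic hyperfinite decomposition. Preprint.

\bibitem[Mor19]{Mor19} T.~Moriyama. Weak density of orbit equivalence classes and free products of infinite abelian groups. arXiv:1902.07886.

\bibitem[TD15]{TD15} R.~D. Tucker-Drob. Weak equivalence and non-classifiability of measure preserving actions. \emph{Ergodic Theory Dynam. Systems} 35 (2015), 293--336.

\bibitem[Wr\'o26]{Wro26} K.~Wr\'obel. Orbit equivalence and total weak mixing of free group actions. arXiv:2608.20165.

\end{thebibliography}

\end{document}
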